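\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathrsfs,xspace}
\usepackage{hyperref}

\newcommand{\defbold}{\textbf}
\newcommand{\inv}{^{-1}}
\newcommand{\ol}{\overline}
\newcommand{\tdlc}{t.d.l.c.\@\xspace}
\newcommand{\triv}{\{1\}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\ms}[1]{\mathscr{#1}}
\newcommand{\grp}[1]{\langle #1 \rangle}
\newcommand{\propP}[1]{(\mathrm{P}_{#1})}
\newcommand{\Gt}{\widetilde{G}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{que}{Question}

\title{Simplicity of groups acting on trees\\ without Tits' independence property}
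\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Tits' simplicity theorem for groups acting on trees obtains abstract simplicity from the independence property $\propP{}$. Without independence, the general theory usually yields only topological simplicity. We show that for cocompact actions on locally finite trees the two notions agree: every topologically simple closed cocompact group of automorphisms of a locally finite tree is abstractly simple. This applies in particular to all the simple boundary $2$-transitive groups of Burger and Mozes.

By passing to a covering tree, we obtain results for an arbitrary nondiscrete, compactly generated, topologically simple, totally disconnected locally compact group $G$. Such a group has a smallest nontrivial normal subgroup, which is abstractly simple and contains an infinite compact commensurated locally normal subgroup. This establishes in general the property (S1) of Caprace, Reid and Willis, and shows that $G$ is abstractly simple if it is locally hereditarily just-infinite. If $G$ is compactly presented then $[G,G]$ is abstractly simple, and $G = [G,G]$ provided that $\mathrm{H}^2(G,\Qb)=0$.
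\end{abstract}

\tableofcontents

\section{Introduction}

Groups acting on trees are the main source of examples for the class $\ms{S}$ of nondiscrete, compactly generated, topologically simple, totally disconnected locally compact (\tdlc) groups. The starting point is a theorem of Jacques Tits \cite{Tits70}. If $G \le \Aut(T)$ has the independence property $\propP{}$ and preserves no end or proper subtree, then the subgroup generated by its arc stabilisers is trivial or \defbold{abstractly simple}, meaning that it has no proper nontrivial normal subgroup at all. The universal groups of Marc Burger and Shahar Mozes \cite{BurgerMozes} and of Simon Smith \cite{SmithDuke} rest on this theorem, and Colin Reid and Smith \cite{ReidSmith} have classified the closed actions with property $\propP{}$ by local action diagrams. Tits' argument extends to the properties $\propP{k}$ of \cite{BanksElderWillis}; see \cite{Castellano,LLMW} for recent constructions in this line.

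Once independence is dropped, the general theorems have a weaker conclusion. The groups produced by Burger and Mozes from boundary $2$-transitive actions \cite{BurgerMozes}, and by M\"oller and Vonk from half-tree fixators \cite{MollerVonk}, are shown only to be \defbold{topologically simple}: they have no proper nontrivial \emph{closed} normal subgroup. Dense normal subgroups have had to be excluded family by family, for instance by Marquis \cite{Marquis} for complete Kac--Moody groups. Whether a group in $\ms{S}$ can have a proper dense normal subgroup is the first of the questions around which Pierre-Emmanuel Caprace, Reid and George Willis organise their study \cite{CRW} of the class.

In this article we settle the matter for cocompact actions on locally finite trees, with no assumption on local actions or on independence.

\begin{thm}[See Section~\ref{sec:tree_proofs}]\label{thm:tree_simple}
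Let $T$ be a locally finite tree and let $G$ be a closed subgroup of $\Aut(T)$ with finitely many orbits on vertices. If $G$ is topologically simple, then $G$ is abstractly simple.
\end{thm}

This is a special case of a result that does not involve simplicity.

\begin{defn}
Let $G$ be a \tdlc group. The \defbold{discrete residual} $\Res(G)$ is the intersection of the open normal subgroups of $G$. A subgroup $N \le G$, not necessarily closed, is \defbold{cobounded} if $G = NC$ for some compact set $C$. An action of $G$ on a connected locally finite graph is \defbold{geometric} if the vertex stabilisers are compact and open and there are finitely many orbits of vertices.
\end{defn}

Dense subgroups and subgroups of finite index are cobounded. The central theorem of the article is the following.

\begin{thm}[See Section~\ref{sec:tree_proofs}]\label{thm:residual}
Let $G$ be a \tdlc group acting geometrically on a tree. Then every cobounded subgroup of $G$ that is normalised by $\Res(G)$ contains $\Res(G)$. In particular, $\Res(G)$ lies in every dense normal subgroup and in every subgroup of finite index.
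\end{thm}

Every compactly generated \tdlc group is the quotient, by a discrete normal subgroup, of a group acting geometrically on a tree. Theorem~\ref{thm:residual} therefore has a consequence for all such groups.

\begin{thm}[See Section~\ref{sec:core}]\label{thm:core}
Let $G$ be a compactly generated \tdlc group. Then $G$ has a normal subgroup $G^\ddagger$, dense in $\Res(G)$, such that every cobounded subgroup normalised by $G^\ddagger$ contains $G^\ddagger$.
\end{thm}

In this generality $G^\ddagger$ cannot be replaced by its closure (Example~\ref{ex:not_closed}). For simple groups we obtain a statement of the same shape as Tits' theorem. A subgroup is \defbold{locally normal} if its normaliser is open, and \defbold{commensurated} if it meets each of its conjugates in a subgroup of finite index.

\begin{thm}[See Section~\ref{sec:simple}]\label{thm:monolith}
Let $G \in \ms{S}$.
\begin{enumerate}[(i)]
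\item Every nontrivial subgroup normalised by $G^\ddagger$ contains $G^\ddagger$. Thus $G^\ddagger$ is the smallest nontrivial normal subgroup of $G$, and it is abstractly simple.
\item The group $G^\ddagger$ contains an infinite compact subgroup $L$ that is commensurated and locally normal in $G$. There is a group topology on $G^\ddagger$, with $L$ as a compact open subgroup, in which $G^\ddagger$ belongs to $\ms{S}$.
\item There is a compact open subgroup $U$ of $G$, with $L \unlhd U$, such that $G/G^\ddagger$ is the quotient of $U/L$ by a countable dense normal subgroup. The group $G$ is abstractly simple if and only if $L$ is open.
\end{enumerate}
\end{thm}

The closest earlier work is that of Caprace, Reid and Willis. In \cite{CRWcore} they show that the \defbold{Tits core} $G^\dagger$, generated by the closures of the contraction groups of the elements of $G$, is contained in every dense subgroup that it normalises. This gives part (i), with $G^\ddagger = G^\dagger$, when some contraction group is nontrivial. In \cite[\S1.3]{CRW} they show that $G \in \ms{S}$ is abstractly simple if and only if it has the following two properties.
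\begin{description}
\item[(S1)] Each nontrivial normal subgroup contains an infinite compact subgroup that is commensurated and locally normal in $G$.
\item[(S2)] Each infinite compact commensurated subgroup is open.
\end{description}
They prove (S1) when $G$ has nontrivial centraliser lattice and when $G$ has a topologically finitely generated compact open subgroup \cite[\S1.8]{CRW}. It is left open for three of the five types into which they divide $\ms{S}$. One of these types consists of the \defbold{locally hereditarily just-infinite} groups, in which every infinite compact locally normal subgroup is open. Theorem~\ref{thm:monolith} removes the extra hypotheses.

\begin{cor}\label{cor:S1}
Every $G \in \ms{S}$ has property \textup{(S1)}, so $G$ is abstractly simple if and only if it has property \textup{(S2)}. Every locally hereditarily just-infinite group in $\ms{S}$ is abstractly simple.
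\end{cor}

Groups acting geometrically on trees are compactly presented, and much of Theorem~\ref{thm:tree_simple} survives for all compactly presented groups. Commutator subgroups below are abstract ones: no closure is taken. We write $\mathrm{H}^2(G,\Qb)=0$ to mean that every topological central extension of $G$ by the discrete group $\Qb$ splits.

\begin{thm}[See Section~\ref{sec:presented}]\label{thm:presented}
Let $G$ be a compactly presented \tdlc group.
\begin{enumerate}[(i)]
\item Every cobounded normal subgroup of $G$ contains $[\Res(G),\Res(G)]$.
\item If $G \in \ms{S}$, then $[G,G] = G^\ddagger$ is abstractly simple and $G/[G,G]$ is divisible. In particular, $G$ has no proper subgroup of finite index.
\item If $G \in \ms{S}$ and $\mathrm{H}^2(G,\Qb)=0$, then $G$ is abstractly simple.
\end{enumerate}
\end{thm}

Part (iii) applies to every group in $\ms{S}$ acting properly and chamber-transitively on a locally finite building (Corollary~\ref{cor:building}). We stress that we do not prove $G = G^\ddagger$ for every $G \in \ms{S}$. Outside the cases just described, our results only locate the possible obstruction, as in Theorem~\ref{thm:monolith}(iii).

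Here is the idea of the proof of Theorem~\ref{thm:residual}. The arguments of \cite{Tits70} and \cite{CRWcore} write a given element as a commutator by moving it along the orbit of a single automorphism. We instead start with a small open subgroup and repeatedly transport it along all the edges of the tree. This produces an ascending chain of compact groups, whose length we cannot control. The key point is that, modulo the bottom term, every element in the chain is a product of a \emph{fixed} number of commutators with \emph{fixed} elements of the given cobounded subgroup. Compactness then lets us shrink the bottom term to the identity. The product is found by successive approximation, in the manner of Serre's proof that a finitely generated pro-$p$ group has closed commutator subgroup (see \cite[Chapter~1]{DDMS}), with our chain in place of the lower central series. We do not need the work of Nikolov and Segal \cite{NikolovSegal} on dense normal subgroups of compact groups, nor the classification of finite simple groups.

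\medskip

The article is organised as follows. Section~\ref{sec:prelim} collects background on the discrete residual, covering trees and compact presentations. Section~\ref{sec:tree} contains the main argument and proves Theorems~\ref{thm:tree_simple} and~\ref{thm:residual}. In Section~\ref{sec:general} we pass to compactly generated groups and prove the remaining results above. Section~\ref{sec:examples} gives applications and examples, and Section~\ref{sec:questions} lists some questions.

\section{Preliminaries}\label{sec:prelim}

We fix conventions in \S\ref{sec:conventions} and recall the discrete residual in \S\ref{sec:res}. Covering trees and compact presentations are discussed in \S\ref{sec:cover}.

\subsection{Groups and graphs}\label{sec:conventions}

Topological groups are Hausdorff. Graphs are nonempty, simple, connected and locally finite; $VX$ is the vertex set of $X$, and $v \sim w$ means that $v$ and $w$ are adjacent. Suppose $G$ acts geometrically on $X$. We write $Q_r(v)$ for the pointwise stabiliser in $G$ of the ball of radius $r$ about $v$. This is a compact open normal subgroup of $G_v = Q_0(v)$, and
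\[
Q_{r+1}(v) \le Q_r(w) \quad \text{whenever } v \sim w.
\]
The action is not assumed to be faithful. A subgroup of $G$ is cobounded if and only if it has finitely many orbits on $VX$.

We use three standard facts. The first is the modular law: if $A$, $B$, $C$ are subgroups with $B \le C$, then $AB \cap C = (A \cap C)B$. The second is a consequence of compactness.

\begin{lem}\label{lem:compact}
Let $(A_i)$ be a downward directed family of compact subsets of a topological group, with intersection $A$. Then every open set containing $A$ contains some $A_i$, and $\bigcap_i BA_i = BA$ for every compact set $B$.
\end{lem}

The third is Dietzmann's lemma.

\begin{lem}[{See \cite[14.5.7]{Robinson}}]\label{lem:Dietzmann}
In any group, a finite conjugation-invariant set of elements of finite order generates a finite subgroup.
\end{lem}

\subsection{The discrete residual}\label{sec:res}

\begin{thm}[{\cite[Corollary~4.1]{CapraceMonod}}]\label{thm:CM}
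Let $G$ be a compactly generated \tdlc group. Then $G/\Res(G)$ has a base of identity neighbourhoods consisting of compact open normal subgroups.
\end{thm}

The next lemma belongs to the theory of discrete residuals developed by Reid (compare \cite{ReidFlat}). We give the short proof.

\begin{lem}\label{lem:no_open}
Let $G$ be a compactly generated \tdlc group. Then no proper open subgroup of $\Res(G)$ is normal in $G$.
\end{lem}

\begin{proof}
After dividing out such a subgroup, we may assume that $R = \Res(G)$ is discrete, and we must show that it is trivial. Take a compact open subgroup $U$ with $U \cap R = \triv$, a compact symmetric generating set $S$, and an open subgroup $U_1 \le U$ with $sU_1s\inv \le U$ for all $s \in S$. By Theorem~\ref{thm:CM} there is an open normal subgroup $O$ of $G$ contained in $RU_1$. Then $O \cap U \le RU_1 \cap U = U_1$, so $s(O \cap U)s\inv \le O \cap U$ for all $s \in S$. Hence $O \cap U$ is an open normal subgroup of $G$. It therefore contains $R$, and so $R = \triv$.
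\end{proof}

\subsection{Covering trees and compact presentations}\label{sec:cover}

A compactly generated \tdlc group $G$ acts geometrically and vertex-transitively on some graph $X$, a \defbold{Cayley--Abels graph} (see \cite[\S2.E]{CdH}). Let $p: T \rightarrow X$ be the universal cover, so that $T$ is a locally finite tree. As in \cite[\S7.1]{ReidSmith}, we lift the action to $T$ by setting
\[
\Gt = \{(g,\varphi) \in G \times \Aut(T) \mid p \circ \varphi = g \circ p\}.
\]
This is a closed subgroup of $G \times \Aut(T)$, acting geometrically and vertex-transitively on $T$. The projection $\pi: \Gt \rightarrow G$ is surjective and restricts to a topological isomorphism $\Gt_x \rightarrow G_{p(x)}$ for each $x \in VT$. Thus $\pi$ is continuous and open. Its kernel $\Lambda$, the group of deck transformations, is discrete.

A locally compact group is \defbold{compactly presented} if it has a presentation with a compact generating set and relators of bounded length. For a discrete group this means finitely presented. We need the following facts.

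\begin{prop}[{See \cite[\S8.A]{CdH}}]\label{prop:cp}
Let $G$ be a compactly generated locally compact group and let $M$ be a closed normal subgroup.
\begin{enumerate}[(i)]
\item If $G$ acts continuously, properly and cocompactly on a simply connected locally finite simplicial complex, then $G$ is compactly presented.
\item If $G/M$ is compactly presented, then $M$ is generated by the $G$-conjugates of a compact set.
\item If $G$ is compactly presented and $M$ is generated by the $G$-conjugates of a compact set, then $G/M$ is compactly presented.
\end{enumerate}
\end{prop}

\section{Cobounded subgroups of groups acting on trees}\label{sec:tree}

This section contains the main argument. Throughout, we fix the following data.
\begin{itemize}
\item A \tdlc group $G$ acting geometrically on a tree $T$. After subdividing the edges, we assume that $G$ acts without inversion.
\item A closed normal subgroup $R$ of $G$ such that no proper open subgroup of $R$ is normal in $G$. We write $R_v = R \cap G_v$.
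\item A cobounded subgroup $N \le G$ normalised by $R$.
\end{itemize}
Our aim is the following.

\begin{thm}\label{thm:main}
We have $R \le N$.
\end{thm}

In \S\ref{sec:systems} we introduce systems of subgroups of vertex stabilisers, and give a local criterion for a system to be as large as possible. In \S\ref{sec:commutators} we define a closure operation on systems and show that it enlarges a system only by a bounded product of commutators. The two ingredients are combined in \S\ref{sec:tree_proofs}.

\subsection{Systems of subgroups}\label{sec:systems}

\begin{defn}
A \defbold{system} $Y = (Y_v)_{v \in VT}$ consists of closed subgroups $Y_v \le R_v$ such that $gY_vg\inv = Y_{gv}$ for all $g \in G$ and $v \in VT$. The system is
\begin{itemize}
\item \defbold{open} if each $Y_v$ is open in $R_v$;
\item \defbold{coherent} if $Y_w \cap G_v \le Y_v$ whenever $v \sim w$;
\item \defbold{contained in $N$} if $Y_v \le N$ for all $v$.
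\end{itemize}
\end{defn}

Each $Y_v$ is a compact normal subgroup of $G_v$. Inclusions, intersections and products of systems are taken vertex by vertex, and intersections and finite products of systems are again systems. To specify a system, it is enough to choose a closed normal subgroup of $G_v$ inside $R_v$ for one vertex $v$ in each $G$-orbit. Hence the open systems form a downward directed family, and for each $v$ the groups $Y_v$, with $Y$ open, form a base of identity neighbourhoods in $R_v$.

The next lemma is the only place where we use that $T$ is a tree.

\begin{lem}\label{lem:coherent}
The group $R$ is generated by the subgroups $R_v$. If $Y$ is an open coherent system, then $Y_v = R_v$ for all $v \in VT$.
\end{lem}

\begin{proof}
If $Y$ is any open system, then $\grp{Y_v \mid v \in VT}$ is open in $R$ and normal in $G$, so it equals $R$. Taking $Y_v = R_v$ gives the first assertion.

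Now suppose that $Y$ is also coherent. For an edge $e = \{v,w\}$ put
\[
Y_e = Y_v \cap G_w = Y_w \cap G_v.
\]
Then $Y_e = G_e \cap Y_v = G_e \cap Y_w$, so $G_e/Y_e$ embeds in both $G_v/Y_v$ and $G_w/Y_w$. By the Bass--Serre structure theorem \cite[I.5.4]{Serre}, $G$ is the fundamental group of a graph of groups on $G \backslash T$, whose groups are the stabilisers of representative vertices and edges. Since $Y$ is equivariant, the groups $G_v/Y_v$ and $G_e/Y_e$ form another graph of groups on $G \backslash T$. There is a homomorphism $\theta$ from $G$ to its fundamental group that restricts to the quotient map on each vertex group.

Vertex groups embed in the fundamental group \cite[I.5.2]{Serre}. So $G_v \cap \ker\theta = Y_v$ for each representative vertex $v$, and by conjugation for every $v \in VT$. In particular $\ker\theta$ contains $\grp{Y_v \mid v \in VT} = R$. Therefore $R_v \le G_v \cap \ker\theta = Y_v$.
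\end{proof}

\subsection{A bounded product of commutators}\label{sec:commutators}

Fix a finite set $F \subseteq VT$ that meets every $N$-orbit of vertices, and put
\[
c = \mathrm{diam}(F)+2.
\]
By equivariance, a system $Y$ is contained in $N$ as soon as $Y_v \le N$ for all $v \in F$.

\begin{defn}\label{def:closure}
A system $Y$ is \defbold{stable} if $Y_w \cap Q_c(v) \le Y_v$ whenever $v \sim w$. Given any system $Y$, put $Y^0 = Y$ and
\[
Y^{r+1}_v = Y^r_v \prod_{w \sim v} \bigl(Y^r_w \cap Q_c(v)\bigr) \qquad (r \ge 0).
\]
The \defbold{stable closure} $Y^*$ of $Y$ is given by $Y^*_v = \ol{\bigcup_{r \ge 0} Y^r_v}$.
\end{defn}

\begin{lem}
Each $Y^r$ is a system, and $Y^*$ is a stable system containing $Y$. If $Y \le Y'$ then $Y^* \le (Y')^*$.
\end{lem}

\begin{proof}
Suppose $Y^r$ is a system. For $w \sim v$ we have $Q_c(v) \le G_w$, so $Y^r_w \cap Q_c(v)$ is a compact normal subgroup of $Q_c(v)$. These subgroups are permuted by $G_v$, so their product is a compact normal subgroup of $G_v$. It follows that $Y^{r+1}$ is a system, and hence that $Y^*$ is a system.

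Since $Q_c(v)$ is open and closed, $Y^*_w \cap Q_c(v)$ is the closure of $\bigcup_r (Y^r_w \cap Q_c(v))$, and this lies in $Y^*_v$. Thus $Y^*$ is stable. The last assertion is clear.
\end{proof}

The point of the following proposition is that the set $\Omega$ does not depend on $Y$. The product over $F$ is a product of sets, taken in any fixed order.

\begin{prop}\label{prop:key}
There is a compact subset $\Omega$ of $N$ such that, for every system $Y$ and every $v \in F$,
\[
Y^*_v \subseteq Y_v \, \Omega \prod_{u \in F} Y_u.
\]
\end{prop}

\begin{proof}
List the pairs $(u,w)$ with $u \in F$ and $w \sim u$ as $(u_1,w_1),\dots,(u_n,w_n)$. For each $i$ choose $h_i \in N$ with $h_i\inv w_i \in F$, and put $A_i = R \cap h_i\inv Q_c(u_i)h_i$. Define
\[
\Phi: A_1 \times \dots \times A_n \rightarrow G; \qquad \Phi(a_1,\dots,a_n) = \prod_{i=1}^n a_i\inv h_i a_i h_i\inv,
\]
and let $\Omega$ be the image of $\Phi$. Then $\Omega$ is compact, and $\Omega \subseteq N$ because $R$ normalises $N$.

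Now let $Y$ be a system and put $Z^r_u = Y^r_u \cap Q_{c-1}(u)$. Each $Z^r$ is a system. If $w \sim u$ then $Q_c(u) \le Q_{c-1}(w)$, so $Y^r_w \cap Q_c(u) = Z^r_w \cap Q_c(u)$. Using the modular law and induction on $r$, we obtain
\begin{equation}\label{eq:Z}
Z^{r+1}_u = Z^r_u \prod_{w \sim u}\bigl(Z^r_w \cap Q_c(u)\bigr) \qquad \text{and} \qquad Y^r_u = Y_u Z^r_u.
\end{equation}

Let $P$ be the pointwise stabiliser of $F \cup \{w_1,\dots,w_n\}$. By the choice of $c$, we have $Q_{c-1}(u) \le P$ for all $u \in F$. Hence
\[
Z^r_F := \prod_{u \in F} Z^r_u \qquad \text{and} \qquad B^r_i := Z^r_{w_i} \cap Q_c(u_i)
\]
are compact normal subgroups of $P$, increasing with $r$. By (\ref{eq:Z}),
\begin{equation}\label{eq:layer}
Z^{r+1}_F = Z^r_F B^r_1 \cdots B^r_n.
\end{equation}
Put $A^r_i = h_i\inv B^r_i h_i$. Then $A^r_i \le A_i$. Moreover, since $h_i\inv w_i \in F$,
\begin{equation}\label{eq:lower}
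A^r_i \le Z^r_{h_i\inv w_i} \le Z^r_F.
\end{equation}
So the groups $B^r_i$, which generate $Z^{r+1}_F$ over $Z^r_F$, are conjugate by the elements $h_i$ to subgroups of $Z^r_F$ itself.

Fix $m \ge 0$ and $y \in Z^m_F$. We claim that for each $r$ with $0 \le r \le m$, there is $a \in A^m_1 \times \dots \times A^m_n$ such that
\[
y \in \Phi(a) Z^r_F.
\]
For $r = m$ we take $a = (1,\dots,1)$. Suppose that $r < m$ and that $y \in \Phi(a)Z^{r+1}_F$, where $a = (a_1,\dots,a_n)$ with $a_i \in A^m_i$. Write $f_i = a_i\inv h_i a_i h_i\inv$, so that $\Phi(a) = f_1 \cdots f_n$. Note that $f_i \in A^m_iB^m_i \subseteq P$.

Given arbitrary elements $b_i \in B^r_i$, put $x_i = h_i\inv b_i h_i \in A^r_i$ and $a' = (a_1x_1,\dots,a_nx_n)$. Then $a_ix_i \in A^m_i$, and the $i$-th factor of $\Phi(a')$ is $x_i\inv f_i b_i$. By (\ref{eq:lower}), each $x_i$ lies in the normal subgroup $Z^r_F$ of $P$. Computing in $P/Z^r_F$, we therefore find
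\[
\Phi(a') \equiv f_1b_1f_2b_2 \cdots f_nb_n = \Phi(a)\, b'_1 b'_2 \cdots b'_n,
\]
where $b'_i = (f_{i+1}\cdots f_n)\inv b_i (f_{i+1} \cdots f_n)$. The conjugating elements lie in $P$ and do not depend on $b_1,\dots,b_n$. Since $B^r_i \unlhd P$, the tuple $(b'_1,\dots,b'_n)$ ranges over all of $B^r_1 \times \dots \times B^r_n$ as $(b_1,\dots,b_n)$ does. By (\ref{eq:layer}), we can thus choose the $b_i$ so that $y \in \Phi(a')Z^r_F$. The claim follows by downward induction.

The case $r=0$ of the claim shows that $Z^m_F \subseteq \Omega Z^0_F$ for all $m$. For $v \in F$ we deduce from (\ref{eq:Z}) that
\[
Y^m_v = Y_vZ^m_v \subseteq Y_v\,\Omega\, Z^0_F \subseteq Y_v \, \Omega \prod_{u \in F}Y_u.
\]
The set on the right is compact and independent of $m$, so it contains $Y^*_v$.
\end{proof}

\begin{cor}\label{cor:inN}
\leavevmode
\begin{enumerate}[(i)]
\item If a system $Y$ is contained in $N$, then so is $Y^*$.
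\item The system $K = \bigcap \{W^* \mid W \text{ an open system}\}$ is contained in $N$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (i) is immediate. For (ii), let $v \in F$. Then $K_v \subseteq W_v \Omega \prod_{u \in F}W_u$ for every open system $W$. The finitely many groups $W_u$ with $u \in F$ can be made arbitrarily small simultaneously, and $\Omega$ is compact. Hence $K_v \subseteq \Omega \subseteq N$.
\end{proof}

\subsection{Proofs of theorems from the introduction}\label{sec:tree_proofs}

Stability concerns only elements that fix a ball of radius $c$, whereas coherence concerns all elements that fix an edge. To get from the first property to the second, we keep track of a finite amount of local information.

\begin{defn}
The \defbold{local type} of a system $Y$ is the family $(Y_vQ_{c+1}(v))_{v \in VT}$. Local types are ordered by inclusion at every vertex.
\end{defn}

There are only finitely many local types, since $G$ has finitely many orbits on $VT$ and each $Q_{c+1}(v)$ has finite index in $G_v$.

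\begin{lem}\label{lem:type}
Let $Y \le E$ be systems of the same local type, with $E$ stable, and let $v \sim w$. Then $E_w = Y_wS$, where the group $S = E_w \cap Q_{c+1}(w)$ is contained in $E_v$.
\end{lem}

\begin{proof}
We have $E_w \le Y_wQ_{c+1}(w)$, so $E_w = Y_wS$ by the modular law. Since $Q_{c+1}(w) \le Q_c(v)$, stability gives $S \le E_w \cap Q_c(v) \le E_v$.
\end{proof}

\begin{prop}\label{prop:coherent}
There is a coherent system $E \ge K$ that is contained in $N$.
\end{prop}

\begin{proof}
By Corollary~\ref{cor:inN}(ii), there are systems that contain $K$ and are contained in $N$. Choose one of them, $Y$ say, whose local type is maximal. By Corollary~\ref{cor:inN}(i), we may replace $Y$ by $Y^*$ and so assume that $Y$ is stable. For $v \in VT$ put
\[
Y'_v = \grp{Y_v,\; Y_w \cap G_v \mid w \sim v},
\]
the subgroup generated as an abstract group. Clearly $Y'_v \le N \cap R_v$.

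We check that $Y'_v$ is closed. For $w \sim v$, the group $Y_w \cap Q_c(v)$ lies in $Y_v$ and has finite index in $Y_w \cap G_v$. So $Y_w \cap G_v$ has finite image in $G_v/Y_v$. The union of these finitely many images is invariant under conjugation by $G_v$. By Lemma~\ref{lem:Dietzmann}, $Y'_v/Y_v$ is finite, and hence $Y'_v$ is closed. Thus $Y'$ is a system contained in $N$.

Put $E = (Y')^*$. This is a stable system containing $Y$, and it is contained in $N$ by Corollary~\ref{cor:inN}(i). By maximality it has the same local type as $Y$. Let $v \sim w$, and write $E_w = Y_wS$ with $S \le E_v$, as in Lemma~\ref{lem:type}. By the modular law,
\[
E_w \cap G_v = (Y_w \cap G_v)S \le Y'_vE_v = E_v.
\]
Hence $E$ is coherent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $E$ be as in Proposition~\ref{prop:coherent}. For each $v$, the compact groups $W^*_v$, with $W$ an open system, form a downward directed family with intersection $K_v$. Apply Lemma~\ref{lem:compact} to the open set $K_vQ_{c+1}(v)$, for one vertex $v$ in each $G$-orbit. We obtain an open system $W_0$ such that $W^*$ has the same local type as $K$ for every open system $W \le W_0$.

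Take such a $W$, and let $v \sim w$. By Lemma~\ref{lem:type} we have $W^*_w = K_wS$ with $S \le W^*_v$. Since $K_w \le E_w$, it follows that $E_wW^*_w = E_wS$. Therefore
\[
E_wW^*_w \cap G_v = (E_w \cap G_v)S \le E_vW^*_v.
\]
Thus the open system $EW^*$ is coherent, and Lemma~\ref{lem:coherent} gives $E_vW^*_v = R_v$ for all $v$. Intersecting over all open $W \le W_0$ and using Lemma~\ref{lem:compact}, we get
\[
R_v = E_vK_v = E_v \le N.
\]
The groups $R_v$ generate $R$ by Lemma~\ref{lem:coherent}, so $R \le N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:residual}]
The group $G$ is compactly generated, so by Lemma~\ref{lem:no_open} we may take $R = \Res(G)$ in Theorem~\ref{thm:main}. For the last assertion, note that a subgroup of finite index contains a normal subgroup of finite index.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree_simple}]
The action of $G$ on $T$ is geometric. If $G$ is discrete there is nothing to prove. Otherwise every open normal subgroup is closed and nontrivial, so $\Res(G) = G$. A nontrivial normal subgroup of $G$ is dense, and hence equals $G$ by Theorem~\ref{thm:residual}.
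\end{proof}

\section{Compactly generated groups}\label{sec:general}

Let $G$ be a compactly generated \tdlc group, and let $X$, $T$, $\Gt$, $p$, $\pi$ and $\Lambda$ be as in \S\ref{sec:cover}. In this section
\[
R = \Res(\Gt).
\]
We define $G^\ddagger$ in \S\ref{sec:core}, specialise to simple groups in \S\ref{sec:simple}, and treat compactly presented groups in \S\ref{sec:presented}.

\subsection{The subgroup $G^\ddagger$}\label{sec:core}

\begin{defn}
We set $G^\ddagger = \pi(R)$, a normal subgroup of $G$.
\end{defn}

The definition involves a choice of $X$. For $G \in \ms{S}$, Theorem~\ref{thm:monolith}(i) will show that the choice does not matter.

\begin{proof}[Proof of Theorem~\ref{thm:core}]
The preimage under $\pi$ of an open normal subgroup is open and normal, so $G^\ddagger \le \Res(G)$. On the other hand, $G/\ol{G^\ddagger}$ is a quotient of $\Gt/R$ by a closed normal subgroup. By Theorem~\ref{thm:CM}, it has a base of identity neighbourhoods consisting of open normal subgroups. Hence $\Res(G) \le \ol{G^\ddagger}$, and so $G^\ddagger$ is dense in $\Res(G)$.

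Let $N \le G$ be cobounded and normalised by $G^\ddagger$. Then $\pi\inv(N)$ is normalised by $R$. It contains $\Lambda$, so it has finitely many orbits on $VT$. By Theorem~\ref{thm:residual} we have $R \le \pi\inv(N)$, that is, $G^\ddagger \le N$.
\end{proof}

\subsection{Simple groups}\label{sec:simple}

\begin{proof}[Proof of Theorem~\ref{thm:monolith}]
Since $G \in \ms{S}$ we have $\Res(G) = G$, so $G^\ddagger$ is dense in $G$.

(i) Let $N$ be a nontrivial subgroup normalised by $G^\ddagger$. The normaliser of $\ol{N}$ is closed and contains $G^\ddagger$, so $\ol{N}$ is normal in $G$. Hence $N$ is dense, and $G^\ddagger \le N$ by Theorem~\ref{thm:core}. The remaining assertions are the cases $N \unlhd G$ and $N \unlhd G^\ddagger$.

(ii) For $v \in VX$ put $L_v = \pi(R \cap \Gt_x)$, where $x$ is any vertex of $T$ with $p(x)=v$. This does not depend on $x$, and $gL_vg\inv = L_{gv}$ for all $g \in G$. Fix $v$, and put $L = L_v$ and $U = G_v$. Then $L$ is a compact normal subgroup of $U$, so it is locally normal. It is commensurated by $G$, because any two compact open subgroups of $R$ are commensurate. If $L$ were finite then $R$ would be discrete, and hence trivial by Lemma~\ref{lem:no_open}. This is impossible since $G^\ddagger$ is dense, so $L$ is infinite.

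Give $G^\ddagger \cong R/(R \cap \Lambda)$ the quotient topology. It is then a nondiscrete \tdlc group in which every $L_w$ is a compact open subgroup, and it is simple by (i). It remains to prove compact generation. By Lemma~\ref{lem:coherent}, $G^\ddagger$ is generated by the groups $L_w$. Being dense, $G^\ddagger$ is transitive on $VX$. So there is a subgroup $M$, generated by $L$ and finitely many other groups $L_w$, such that the orbit $Mv$ contains all neighbours of $v$. As $X$ is connected, $M$ is transitive on $VX$. Thus $M$ contains every $L_w$, and $M = G^\ddagger$.

(iii) Density gives $G = G^\ddagger U$, and shows that $G^\ddagger \cap U$ is dense in $U$. Hence $G/G^\ddagger \cong (U/L)/D$, where $D = (G^\ddagger \cap U)/L$ is a dense normal subgroup of $U/L$. By (ii), $L$ is an open subgroup of the $\sigma$-compact group $G^\ddagger$, so $D$ is countable.

If $L$ is open in $G$, then $G^\ddagger$ is open and dense, so $G = G^\ddagger$ is abstractly simple. Conversely, if $G$ is abstractly simple then $G = G^\ddagger$. The compact group $U/L = D$ is then countable, hence finite, and $L$ is open.
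\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:S1}]
Every nontrivial normal subgroup contains $L$, which gives (S1). The equivalence with (S2) then follows from the criterion of \cite[\S1.3]{CRW} recalled in the introduction. If $G$ is locally hereditarily just-infinite, then $L$ is open and Theorem~\ref{thm:monolith}(iii) applies.
\end{proof}

\subsection{Compactly presented groups}\label{sec:presented}

Put $H = \Gt/R$, let $q: \Gt \rightarrow H$ be the quotient map, and put $\Delta = q(\Lambda)$.\begin{proof}[Proof of Theorem~\ref{thm:presented}]
(i) By Proposition~\ref{prop:cp}(ii), the discrete group $\Lambda$ is generated by the $\Gt$-conjugates of finitely many elements $\lambda_1,\dots,\lambda_k$. Each $\lambda_i$ has open centraliser in $\Gt$, since it lies in a discrete normal subgroup. By Theorem~\ref{thm:CM}, there is a compact open normal subgroup $O$ of $H$ that centralises $q(\lambda_1),\dots,q(\lambda_k)$. The centraliser of $O$ is closed and normal in $H$, so it contains $\ol{\Delta}$. Now $\ol{\Delta} = \Delta(\ol{\Delta} \cap O)$, and the second factor is central in $\ol{\Delta}$. Hence $\ol{\Delta}/\Delta$ is abelian.

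Since $\pi$ and $q$ are open, Theorem~\ref{thm:core} gives
\[
\pi\inv(G^\ddagger) = R\Lambda = q\inv(\Delta) \qquad \text{and} \qquad \pi\inv(\Res(G)) = \ol{R\Lambda} = q\inv(\ol{\Delta}).
\]
Thus $\Res(G)/G^\ddagger \cong \ol{\Delta}/\Delta$ is abelian. So $[\Res(G),\Res(G)] \le G^\ddagger$, and (i) follows from Theorem~\ref{thm:core}.

(ii) Suppose $G \in \ms{S}$. Then $[G,G] \le G^\ddagger$ by the above. The group $G$ is not abelian, since it has a proper nontrivial open subgroup. So $[G,G] = G^\ddagger$, and this group is abstractly simple, by Theorem~\ref{thm:monolith}(i).

We now have $\ol{\Delta} = H$, so $O$ is central in $H$. Replacing $O$ by an open subgroup, we may assume that $O = q(V)$ for a compact open subgroup $V$ of $\Gt$. Put $D = \Delta \cap O$. Then $H = \Delta O$, the group $D$ is dense in $O$, and
\begin{equation}\label{eq:quotient}
G/G^\ddagger \cong H/\Delta \cong O/D.
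\end{equation}

We claim that $D$ is finitely generated. By Lemma~\ref{lem:coherent} and the transitivity of $\Gt$ on $VT$, the group $q\inv(O) = RV$ is generated by the $\Gt$-conjugates of a compact set. By Proposition~\ref{prop:cp}(i) and (iii), the discrete group $\Delta/D \cong H/O$ is finitely presented. Choose a finitely generated subgroup $\Delta_0 \le \Delta$ that contains each $q(\lambda_i)$ and satisfies $\Delta_0O = H$. Since $O$ is central, $\Delta_0$ is normal in $H$, and so $\Delta_0 = \Delta$. Thus $\Delta$ is finitely generated and $\Delta/D$ is finitely presented, so $D$ is generated by the $\Delta$-conjugates of a finite set. As $D$ is central, the claim follows.

For $n \ge 1$, the subgroup $O^n$ of $n$-th powers in the compact abelian group $O$ is closed. The image of $D$ in $O/O^n$ is finite and dense, so $O = DO^n$. By (\ref{eq:quotient}), $G/G^\ddagger$ is divisible. A normal subgroup of finite index in $G$ is nontrivial, so it contains $G^\ddagger$. It is therefore $G$, because a divisible group has no nontrivial finite quotient.

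(iii) Keep the notation of (ii), and put $E = RV/(R \cap \Lambda)$. Since $H = \Delta O$ we have $\Gt = \Lambda RV$, so $\pi$ induces a continuous open surjection $E \rightarrow G$. Its kernel $(\Lambda \cap RV)/(\Lambda \cap R)$ is discrete, and $q$ identifies it with $D$. The kernel is central in $E$, because $RV/R \cong O$ is abelian and hence $[\Lambda \cap RV, RV] \le \Lambda \cap R$.

Suppose that $D$ is infinite. Being finitely generated and abelian, it admits a nonzero homomorphism $\chi: D \rightarrow \Qb$. The group
\[
(E \times \Qb)/\{(d,-\chi(d)) \mid d \in D\}
\]
is a topological central extension of $G$ by $\Qb$. By hypothesis it splits, so $\chi$ extends to a continuous homomorphism from $E$ to the discrete group $\Qb$. But $E$ is generated by compact subgroups, by Lemma~\ref{lem:coherent}, so every such homomorphism is zero. This contradiction shows that $D$ is finite. Since $D$ is dense in $O$, we get $D = O$, and then $G = G^\ddagger$ by (\ref{eq:quotient}).
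\end{proof}

\section{Examples}\label{sec:examples}

We apply our results to some familiar classes of groups acting on trees in \S\ref{sec:ex_trees}, and to groups acting on buildings in \S\ref{sec:ex_buildings}. In \S\ref{sec:limits} we show that two hypotheses of Theorem~\ref{thm:residual} cannot be relaxed.

\subsection{Groups acting on trees}\label{sec:ex_trees}

Write $G^{(\infty)}$ for the intersection of the open subgroups of finite index in $G$. For $G \le \Aut(T)$, write $G^{++}$ for the closed subgroup generated by the pointwise stabilisers of half-trees.

\begin{cor}\label{cor:trees}
Let $T$ be a locally finite tree in which every vertex has degree at least $3$, and let $G$ be a closed subgroup of $\Aut(T)$.
\begin{enumerate}[(i)]
\item If $G$ acts $2$-transitively on the ends of $T$, then $G^{(\infty)}$ is abstractly simple.
\item If $G$ preserves no end or proper subtree, and $G^{++}$ has finitely many orbits on $VT$, then $G^{++}$ is abstractly simple.
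\end{enumerate}
\end{cor}

\begin{proof}
In (i), the group $G^{(\infty)}$ is closed, edge-transitive and topologically simple by \cite[Lemma~3.1.1 and Proposition~3.1.2]{BurgerMozes}. In (ii), the group $G^{++}$ is topologically simple by \cite[Theorem~2.4]{MollerVonk}. Now apply Theorem~\ref{thm:tree_simple}.
\end{proof}

Part (i) covers all the groups in the compact space of topologically simple boundary $2$-transitive groups studied by Caprace and Radu \cite{CapraceRadu}, including any that arise only as limits.

Theorem~\ref{thm:residual} also controls all normal subgroups, closed or not, under a hypothesis on local actions alone. A transitive permutation group is \defbold{semiprimitive} if each normal subgroup is transitive or semiregular; primitive groups are examples.

\begin{cor}
Let $T$ be a locally finite tree and let $G$ be a closed subgroup of $\Aut(T)$, such that each $G_v$ induces a semiprimitive group on the neighbours of $v$. Then every normal subgroup $N$ of $G$ either acts freely on the arcs of $T$ or contains $\Res(G)$.
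\end{cor}

\begin{proof}
The local actions are transitive, so $G$ is transitive on edges. Suppose some $g \in N \smallsetminus \triv$ fixes an arc. Then $g$ fixes some vertex $u$ and one neighbour of $u$, while moving another. So $N_u$ is not semiregular on the neighbours of $u$, and hence it is transitive on them. The same holds at every vertex of $Gu$. If $w$ is a neighbour of $u$, it follows that the orbit $Nw$ contains every vertex at even distance from $w$. Thus $N$ is cobounded, and Theorem~\ref{thm:residual} applies.
\end{proof}

\subsection{Groups acting on buildings}\label{sec:ex_buildings}

\begin{cor}\label{cor:building}
Suppose that $G \in \ms{S}$ acts on a locally finite building of finite rank, preserving types, transitively on chambers and with compact open chamber stabilisers. Then $G$ is abstractly simple.
\end{cor}

\begin{proof}
The Davis realisation of the building is a contractible locally finite complex \cite[Chapter~18]{Davis}. The group $G$ acts on it with a finite strict fundamental domain, whose isotropy groups $P_J$ are the stabilisers of the spherical residues containing a fixed chamber. These groups are compact and open. Thus $G$ is compactly presented by Proposition~\ref{prop:cp}(i), and $G$ is the direct limit of the groups $P_J$ by \cite[II.12.21]{BH}.

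Let $E \rightarrow G$ be a topological central extension by $\Qb$, and let $E_J$ be the preimage of $P_J$. A compact open subgroup of $E_J$ meets $\Qb$ trivially and has finitely many conjugates in $E_J$. The quotient of $E_J$ by their intersection is a central extension of a finite group by $\Qb$, and such an extension splits. Hence $E_J \rightarrow P_J$ has a continuous homomorphic section. This section is unique, because $P_J$ has no nonzero continuous homomorphism to $\Qb$.

By uniqueness, the sections are compatible with inclusions among the groups $P_J$. They therefore define a homomorphic section $G \rightarrow E$, which is continuous because it is continuous on an open subgroup. So $\mathrm{H}^2(G,\Qb)=0$, and Theorem~\ref{thm:presented}(iii) applies.
\end{proof}

For the completion of a Kac--Moody group over a finite field in the automorphism group of its building, this gives a uniform way to pass from topological simplicity to the abstract simplicity established in \cite{Marquis}, without using root groups.

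\subsection{The hypotheses of Theorem~\ref{thm:residual}}\label{sec:limits}

\begin{ex}
Let $G = \Fb_2((t)) \rtimes \grp{\sigma}$, where $\sigma$ acts as multiplication by $t$. This is an ascending HNN extension of $\Fb_2[[t]]$, so it acts geometrically on a tree, and $\Res(G) = \Fb_2((t))$. The normal subgroup $\Fb_2[t,t\inv]$ is proper and dense in $\Res(G)$. So in Theorem~\ref{thm:residual}, coboundedness cannot be weakened to the condition that the closure of the subgroup contains $\Res(G)$.
\end{ex}

\begin{ex}\label{ex:not_closed}
Let $A = \Fb_2((t))$, $C = t\Fb_2[[t]]$ and $C_0 = t\Fb_2[t]$. For $f = \sum_n f_nt^n \in A$, put $f^\flat = \sum_{n \ge 1}f_{-n}t^n \in C_0$. Let the free group $\Gamma$ on $\sigma$ and $\tau$ act on $A \oplus C$ by the continuous automorphisms
\[
\sigma(f,z) = (tf,z), \qquad \tau(f,z) = (f,z+f^\flat).
\]
Then $G = (A \oplus C) \rtimes \Gamma$ is a compactly generated \tdlc group. An open normal subgroup of $G$ contains $A$, by $\sigma$-invariance, and then contains $C_0$, by $\tau$-invariance. Being closed, it contains $A \oplus C$. So $\Res(G) = A \oplus C$.

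On the other hand, $\Gamma$ preserves $A \oplus C_0$ and acts trivially on the quotient $C/C_0$. Thus $(A \oplus C_0) \rtimes \Gamma$ is a dense normal subgroup of $G$ that does not contain $\Res(G)$. So Theorem~\ref{thm:residual} fails for general compactly generated groups, and $G^\ddagger$ need not be closed.
\end{ex}

\section{Questions}\label{sec:questions}

We end with three questions suggested by our results. The first is whether the cohomological hypothesis in Theorem~\ref{thm:presented}(iii) is needed. By part (ii) of that theorem, this amounts to the following.

\begin{que}
Is there a compactly presented group $G \in \ms{S}$ with $[G,G] \neq G$?
\end{que}

Caprace, Reid and Willis suspect that groups of atomic type, in the sense of \cite[\S1.4]{CRW}, do not exist. Such a group would have trivial centraliser lattice and would not be abstractly simple. Theorem~\ref{thm:monolith} reduces the exclusion of these groups to a question about the single subgroup $L$.

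\begin{que}
Suppose $G \in \ms{S}$ has trivial centraliser lattice. Is the subgroup $L$ of Theorem~\ref{thm:monolith} open?
\end{que}

For $G \in \ms{S}$, the Tits core $G^\dagger$ is either trivial or equal to $G^\ddagger$, by \cite{CRWcore} and Theorem~\ref{thm:monolith}(i). Our argument transports subgroups along all paths in a tree, and gives no information about periodic ones. It therefore leaves open the following special case of \cite[Question~3]{CRW}.

\begin{que}
Suppose $G \in \ms{S}$ acts geometrically on a tree. Does some element of $G$ have nontrivial contraction group? By Theorem~\ref{thm:tree_simple}, this is equivalent to asking whether $G = G^\dagger$.
\end{que}

\end{document}
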